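\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\osc}{osc}

\title{Weak KPZ universality for quasilinear growth models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quasilinear growth model $\partial_th=a(\partial_xh)\partial_x^2h+\sqrt\eps\,G(\partial_xh)+\text{noise}$ converges to the KPZ equation under the weakly asymmetric scaling. The diffusivity $a$ is any even Lipschitz function bounded above and below, and $G$ is any even Lipschitz function. Neither the noise nor the nonlinear part of the smoothing mechanism is small, and no invariant measure is used. The convergence is uniform and in probability, with an algebraic rate for H\"older initial data. The proof derives a second order Boltzmann--Gibbs principle from the dynamics alone, by an induction on scales that starts from a homogenisation estimate.
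\end{abstract}

\maketitle

\section{Introduction}

We study the limit $\eps\to0$ in the quasilinear stochastic partial differential equation
\begin{equation}\label{EqMacro}
\partial_tu_\eps=a\big(\sqrt\eps\,\partial_xu_\eps\big)\,\partial_x^2u_\eps+\eps^{-1}G\big(\sqrt\eps\,\partial_xu_\eps\big)+\xi_\eps-C_\eps
\end{equation}
on the circle $\R/\mathbb Z$. Here $\xi_\eps$ is the convolution in space of a spacetime white noise $\xi$ with $\eps^{-1}\rho(\cdot/\eps)$, where $\rho$ is smooth, even, supported in $[-1,1]$ and of integral $1$. We assume throughout that
\[
a \text{ and } G \text{ are even and Lipschitz},\qquad \Lambda^{-1}\le a\le\Lambda,
\]
for some $\Lambda\ge1$, which can be arbitrarily large. Our main result, Theorem \ref{ThmMain}, says that for suitable constants $C_\eps$ the function $u_\eps$ converges uniformly, in probability, to the solution of the KPZ equation
\begin{equation}\label{EqKPZ}
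\partial_tu=\nu\,\partial_x^2u+\lambda\,(\partial_xu)^2+\xi,
\end{equation}
with homogenised coefficients $\nu>0$ and $\lambda\in\R$. Equation \eqref{EqKPZ} is understood in the Cole--Hopf sense. With $\kappa:=\lambda/\nu$, the function $e^{\kappa u}$ is the It\^o solution of $\partial_tz=\nu\partial_x^2z+\kappa z\xi$. When $\lambda=0$, the function $u$ solves the additive stochastic heat equation.

\smallskip

The theory of quasilinear singular equations started with the works of Otto and Weber \cite{OW}, Furlan and Gubinelli \cite{FG}, and Bailleul, Debussche and Hofmanov\'a \cite{BDH}. Gerencs\'er and Hairer \cite{GH}, and Bailleul and Mouzard \cite{BM}, developed its analytic side in a regime that contains the equation
\[
\partial_tu-d(u)\partial_x^2u=f(u)\xi+g(u)(\partial_xu)^2.
\]
The renormalisation of this equation is worked out in \cite{BHK,BGN}. These works rely on the continuity of the diffusivity $d(u)$, which can be frozen locally. In \cite{BM}, for instance, the second order term generates infinitely many reference functions of equal regularity, and they can be summed because $d(u)-d(u_0)$ is small. The diffusivity of a growing interface depends on its slope. In \eqref{EqMacro} it oscillates by an amount of order one on the scale $\eps$, and it cannot be frozen.

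\smallskip

The weak universality conjecture predicts that the equation of Kardar, Parisi and Zhang \cite{KPZ} describes every one dimensional interface with a smoothing mechanism, a short range noise and a weak lateral growth. The first result is due to Bertini and Giacomin \cite{BG}, for the exclusion process. Hairer and Quastel \cite{HQ} treated the model \eqref{EqMacro} with constant $a$, polynomial $G$ and a noise mollified in spacetime. More general functions $G$ and more general linear smoothing operators are covered in \cite{HX,KWX}. Nonlinear smoothing mechanisms have been treated with energy solutions \cite{GJ,GP,DGP} and with approximate Cole--Hopf transforms \cite{DT,Ya}. Both methods use explicit invariant measures, for the dynamics or for its leading part. Adhikari and Chatterjee \cite{AC} deal with general growth rules when the noise is weak. For the microscopic model behind \eqref{EqMacro}, no explicit invariant measure is available when $a$ is not constant, even if $G=0$. Cardaliaguet, Dirr and Souganidis \cite{CDS} obtained the deterministic hydrodynamic limit of models of this type with $G=0$. To our knowledge, Theorem \ref{ThmMain} is the first derivation of the KPZ equation in which the smoothing mechanism is nonlinear at leading order and no invariant measure or exact algebraic structure is used.

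\smallskip

$\bullet$ Here is the mechanism of the proof. Set
\[
N:=\eps^{-1},\qquad\theta:=\sqrt\eps,\qquad A(v):=\int_0^va.
\]
The function $h(t,x):=\eps^{-1/2}\big(u_\eps(\eps^2t,\eps x)+C_\eps\eps^2t\big)$ and its slope $v:=\partial_xh$ satisfy
\begin{equation}\label{EqMicro}
dh=\big(\partial_xA(v)+\theta G(v)\big)dt+\rho*dW
\end{equation}
on the circle of length $N$, for a cylindrical Wiener process $W$. At scale $\ell$, the height fluctuates by $\ell^{1/2}$ and the mean slope $p$ by $\ell^{-1/2}$. For an even function $f$, we need to know that the conditional expectation of $f(v)$, given the past at time distance $\ell^2$, is a constant plus a multiple of $p^2$, up to $o(\ell^{-1})$. This information is usually read off the invariant measure.

We obtain it by induction on $\ell$. Suppose that \eqref{EqMicro} is close to a linear equation up to the scale $K\ell$. The Cameron--Martin formula then shows that the dynamics turns any Lipschitz observable of scale $\ell$ into a quadratic polynomial in $p$, with an error smaller by a factor $K^{-3/2}$. This error is again controlled in Lipschitz norm, so the step can be iterated. In return, the resulting bounds on conditional expectations show that \eqref{EqMicro} is close to a linear equation at the next scale. A homogenisation estimate starts the induction, which reaches a scale $R$ smaller than $N$ by a tiny power of $N$. On time intervals of length $R^2$, an exponential of $h$ then solves the multiplicative heat equation up to an error that is a fixed negative power of $N$. The maximum principle adds up the errors made on the $N^2/R^2$ intervals.

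Several ideas are borrowed. The approximate Cole--Hopf transform comes from \cite{BG,DT}, and the second order Boltzmann--Gibbs principle and its multiscale proof from Gon\c calves and Jara \cite{GJ}. A scale by scale analysis of KPZ type equations appears in \cite{KM}. Trading a change of initial condition for a shift of the noise, up to a small residue, is the device of Hairer and Mattingly \cite{HM}. The homogenisation of the linearised equation goes back to Naddaf and Spencer \cite{NS}, and we approximate its coefficient by a local one as in \cite{AFK}. The last step is the usual argument for monotone and consistent schemes \cite{BS}.

\smallskip

Section \ref{SecScale} sets up the change of scale. Section \ref{SecMain} runs the induction and proves Theorem \ref{ThmMain}. Appendix \ref{AppBasics} collects basic parabolic estimates, and the homogenisation estimate is proved in Appendix \ref{AppHom}.

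\medskip

\noindent\textbf{Notations.}

$\bullet$ Functions on the circle of length $N$ are seen as periodic functions on $\R$. The continuous ones are called \emph{profiles}. The filtration of $W$ is $(\cF_t)$. A number is \emph{dyadic} if it is a power of $2$.

$\bullet$ We fix a small $\delta>0$ and a dyadic $r\in[N^\delta,2N^\delta)$. The exponents $c,c_0,c_1,C,C_0$ never depend on $\delta$. We decrease $\delta$ finitely many times, in a way that depends only on these exponents.

$\bullet$ All objects depend on $N$. Following \cite{EKY}, up to an additive term, we write $X\prec B$, or $X=O_\prec(B)$, if for all $\alpha,D>0$
\[
\mathbb P\big(|X|>N^\alpha B+N^{-D}\big)\le N^{-D}
\]
for $N$ large, uniformly in the times, points and scales involved. A quantity is \emph{negligible} if it is $O_\prec(0)$. An event is negligible if its probability is $O(N^{-D})$ for all $D$. The variables that we integrate have moments bounded by powers of $N$; see Appendix \ref{AppBasics}. So for deterministic $B$, the bound $X\prec B$ is equivalent to the same bound on each $L^p(\Omega)$ norm of $X$. A union bound on a polynomially fine grid allows us to take suprema in $x$.

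\section{Change of scale}\label{SecScale}

Denote by $h^\ph$ the solution of \eqref{EqMicro} started from the profile $\ph$, and by $v^\ph$ its slope. The difference $w=h^\ph-h^\psi$ of two solutions satisfies
\begin{equation}\label{EqDiff}
\partial_tw=\partial_x(\tilde a\,\partial_xw)+\theta b\,\partial_xw,\qquad\tilde a:=\int_0^1a\big(sv^\ph+(1-s)v^\psi\big)ds,
\end{equation}
with $|b|\le\mathrm{Lip}(G)$. In particular $\|w(t)\|_\infty$ is nonincreasing. With $\nu$ the constant from Theorem \ref{ThmHom} below, set $P_t:=e^{\nu t\partial_x^2}$ and
\[
Y_s(t):=\int_s^tP_{t-s'}(\rho*dW_{s'}),\qquad Y:=Y_0,\qquad J(v):=A(v)-\nu v .
\]

\subsection{Almost linear dynamics}

We measure profiles with the seminorms
\[
\|\ph\|_{\ell,x}:=\ell^{-1/2}\sup_{y\in\R}e^{-|y-x|/\ell}|\ph(y)-\ph(x)|,\qquad\|\ph\|_\ell:=\|\ph\|_{\ell,0},\qquad\|\ph\|_*:=\sup_{\ell\ge r,\,x}\|\ph\|_{\ell,x}.
\]
One has $\|P_t\ph\|_*\le\|\ph\|_*$ and, for $K\ge1$,
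\begin{equation}\label{EqNorms}
\begin{gathered}
\|\ph\|_{\ell,y}\le2e^{|x-y|/\ell}\|\ph\|_{\ell,x},\qquad\|\ph\|_{\ell,x}\le K^{1/2}\|\ph\|_{K\ell,x},\\
\|P_{K^2\ell^2}\ph\|_{\ell,x}\lesssim K^{-1/2}\|\ph\|_{K\ell,x}.
\end{gathered}
\end{equation}
The increment of $Y_s(t)$ between $x$ and $y$ has variance $O(|x-y|)$. Hence $\|Y_s(t)\|_*\le\log N$ outside a negligible event.

\begin{defn}
A profile $\ph=\ph_N$ is \textbf{tame} if $\|\ph\|_*\prec1$. The dynamics is \textbf{$\eta$-linear at scale $\ell$} if, for all deterministic tame $\ph,\psi$, with $w=h^\ph-h^\psi$ and $t=\ell^2$,
\begin{align}
\osc\big(h^\ph(t)-P_t\ph-Y(t)\big)&\prec\eta\,\ell^{1/2},\label{EqLin1}\\
w(t,x)-P_tw(0)(x)&\prec\eta\,\ell^{1/2}\|w(0)\|_{\ell,x}.\label{EqLin2}
\end{align}
\end{defn}

An estimate that holds for all tame profiles is uniform on $\{\|\ph\|_*\le B_N\}$, for any given $B_N=N^{o(1)}$. To see this, choose a nearly worst profile for each $N$. A random tame profile satisfies such a bound outside a negligible event. By the Markov property, we can therefore restart our estimates at any deterministic time at which the solution is tame. We do so without further comment.

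The induction starts from the following result, proved in Appendix \ref{AppHom}.

\begin{thm}\label{ThmHom}
There are constants $\nu>0$ and $c_0\in(0,1/2)$, depending only on $a$ and $\rho$, such that the dynamics is $\ell^{-c_0}$-linear at every scale $\ell\in[r,N^{1/4}]$.
\end{thm}

Set $\eta_0:=r^{-c_0}$, and let $K_0$ be the largest dyadic number below $\eta_0^{-1/10}$. Almost linearity extends to slightly larger scales, with a loss.

\begin{prop}\label{PropExt}
Let $N^{1/4}\le L\le N/K_0$, and assume that the dynamics is $\eta_0$-linear at all scales in $[r,L]$. Set $L_+:=K_0L$, and let $\ph,\psi$ be tame.
\begin{itemize}
\item[(i)] The profile $h^\ph(t)$ is tame for $t\le L_+^2$.
\item[(ii)] The dynamics is $K_0^{-2}$-linear at all scales in $[r,L_+]$.
\item[(iii)] For $r^2\le\ell^2\le t\le L_+^2$, one has $\|w(t)\|_{\ell,x}\prec\|w(0)\|_{\sqrt t,x}$.
\end{itemize}
\end{prop}

\begin{proof}
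(i) By Lemma \ref{LemBasic}(b), it suffices to consider integer times. By the same lemma, there is $B=N^{o(1)}$ that bounds $\|h^\ph(t)\|_*$ for $t\le r^2$ outside a negligible event. We may assume that $B\ge4\|\ph\|_*+4\log N$. Let $t>r^2$, and suppose that $\|h^\ph(s)\|_*\le B$ at all earlier integer times. Let $\ell\ge r$ be dyadic.

If $K_0\ell\le L\wedge\sqrt t$, we restart at time $t-K_0^2\ell^2$. Then \eqref{EqNorms} and \eqref{EqLin1} give
\[
\|h^\ph(t)\|_{\ell,x}\le CK_0^{-1/2}B+\log N+O_\prec(K_0^{1/2}\eta_0).
\]
Otherwise, cut $[0,t]$ into $O(K_0^2)$ intervals with integer lengths in $[r^2,t\wedge L^2]$. Apply \eqref{EqLin1} on each of them, and transport the errors to time $t$ with the heat semigroup. This gives
\begin{equation}\label{EqSum}
\osc\big(h^\ph(t)-P_t\ph-Y(t)\big)\prec K_0^2\eta_0\,(L\wedge\sqrt t)^{1/2},
\end{equation}
so $\|h^\ph(t)\|_{\ell,x}\le\|\ph\|_*+\log N+O_\prec(K_0^{5/2}\eta_0)$.

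In both cases $\|h^\ph(t)\|_{\ell,x}\le B/2$, and hence $\|h^\ph(t)\|_*\le B$. The exceptional events are negligible uniformly in $t$, because $B$ is fixed.

(ii) Estimate \eqref{EqLin1} follows from \eqref{EqSum}, which now holds for real $t$ too. For \eqref{EqLin2}, take $\ell\in[L,L_+]$ and assume that $w(0,x)=0$. Use the norm
\[
|w|:=\sup_y\frac{|w(y)|}{\cosh((y-x)/\ell)},
\]
in which $P_s$ has norm at most $e^{\nu s/\ell^2}$. Cut $[0,\ell^2]$ into $O(K_0^2)$ intervals of length comparable to $L^2$ and at most $L^2$. On the interval that starts at time $s$, the error in \eqref{EqLin2} has norm $O_\prec(\eta_0|w(s)|)$. The discrete Gronwall lemma bounds the total error by $O_\prec(K_0^2\eta_0|w(0)|)$, and $|w(0)|\le2\ell^{1/2}\|w(0)\|_{\ell,x}$.

(iii) For $\ell\le\ell'\le K_0\ell$, point (ii) and \eqref{EqNorms} give $\|w(t)\|_{\ell,x}\prec\|w(t-\ell'^2)\|_{\ell',x}$. Iterate this along a chain $\ell=\ell_0\le\ell_1\le\dots\le\ell_n$ with ratios at most $K_0$ and $\ell_1^2+\dots+\ell_n^2=t$. The chain can be chosen with $n$ bounded independently of $N$, and then $\ell_n$ is comparable to $\sqrt t$.
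\end{proof}

\subsection{Observables}

\begin{defn}
An \textbf{observable} is a function $\Phi$ of a profile that is invariant under the addition of constants and satisfies $|\Phi(\ph)|\le(N+\osc\ph)^C$. It has \textbf{size $M$ at scale $\ell$} if, for all tame $\ph,\psi$,
\[
\Phi(\ph)\prec M,\qquad\Phi(\ph)-\Phi(\psi)\prec M\|\ph-\psi\|_\ell .
\]
It is \textbf{even} or \textbf{odd} according to its parity under the reflection $\ph\mapsto\ph(-\,\cdot)$.
\end{defn}

Set $\cT_s\Phi(\ph):=\E\,\Phi(h^\ph(s))$. Since $a$, $G$ and $\rho$ are even, $\cT_s$ preserves parity. The next theorem is the main tool of this work.

\begin{thm}\label{ThmStep}
Let $K$ be larger than some positive power of $N$, let $L\ge K^2r$, and suppose that $L':=KL\le N$. Assume that the dynamics is $K^{-2}$-linear at all scales in $[K^{-2}L,L']$ and preserves tameness up to time $L'^2$. Let $\Phi$ have size $M$ at scale $L$, and let $s\in[L'^2/8,L'^2]$.

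Then there are numbers $z_j=z_j(s)\prec M$ such that
\[
\cT_s\Phi-\big(z_0+z_1\mathsf p+z_2\mathsf p^2\big),\qquad\text{where }\ \mathsf p(\ph):=L^{1/2}\,\partial_xP_s\ph(0),
\]
has size $K^{-3/2}M$ at scale $L'$. If $\Phi$ is even then $z_1=0$, and if $\Phi$ is odd then $z_0=z_2=0$. Moreover $z_j(s)-z_j(s')\prec K^{-1/2}M$ for $s,s'$ in the above range.
\end{thm}

Note that $\mathsf p$ has size $K^{-1/2}$ at scale $L'$.

\begin{proof}
$\bullet$ \emph{A Gaussian model.} Let $\chi$ be an even smooth cutoff at scale $L\log^2N$, equal to $1$ on $|x|\le L\log^2N$. For a profile $\psi$, define
\[
\iota\psi:=\chi\,\big(P_s\psi-P_s\psi(0)\big),\qquad k_\psi(t):=\mathbf 1_{s-L^2\le t\le s}\;(\partial_t-\nu\partial_x^2)\Big(\frac{t-s+L^2}{L^2}\,\iota\psi\Big).
\]
Shifting the noise $dW$ by $k_\psi\,dt$ adds $\rho*\iota\psi$ to $Y(s)$. On $|x|\le L'$ one has $|\partial_x^jP_s\psi|\lesssim L'^{1/2-j}\|\psi\|_{L'}$ for $j\ge1$. Taylor's formula therefore gives
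\begin{equation}\label{EqControl}
k_\psi=\mathsf p(\psi)\,k^\circ+k'_\psi,\qquad\|k^\circ\|_{L^2}\prec1,\qquad\|k'_\psi\|_{L^2}\prec K^{-3/2}\|\psi\|_{L'} .
\end{equation}
Here $k^\circ$ is built in the same way from $L^{-1/2}x\chi(x)$, so it is odd in $x$. We also have
\begin{equation}\label{EqIota}
\|\partial_x^jk_\psi\|_\infty\prec L^{-3/2-j}\|\psi\|_{L'}\quad(j\le2),\qquad\|P_s\psi-\rho*\iota\psi\|_L\prec K^{-3/2}\|\psi\|_{L'} .
\end{equation}
For the last bound, use that $\rho$ preserves affine functions on the region where $\chi=1$, and use the weight $e^{-|x|/L}$ elsewhere.

Denote by $I_n$ the multiple Wiener integrals, and set $\cE(k):=\exp\big(I_1(k)-\frac12\|k\|^2_{L^2}\big)$. By the Cameron--Martin formula,
\[
\Theta(\ph):=\E\,\Phi\big(Y(s)+\rho*\iota\ph\big)=\E\big[\Phi(Y(s))\,\cE(k_\ph)\big]=\sum_{n\ge0}\frac1{n!}\,\E\big[\Phi(Y(s))\,I_n(k_\ph^{\otimes n})\big].
\]
Since $\|k_\ph\|_{L^2}\prec K^{-1/2}\|\ph\|_{L'}$, the sum over $n\ge3$ has size $K^{-3/2}M$ at scale $L'$. By \eqref{EqControl}, so does the error made in replacing $k_\ph$ by $\mathsf p(\ph)k^\circ$ for $n=1,2$. Thus $\Theta$ has the required expansion, with
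\[
z_j:=\frac1{j!}\,\E\big[\Phi(Y(s))\,I_j\big((k^\circ)^{\otimes j}\big)\big].
\]
The statement on parity follows by reflecting the noise. For $s<s'$, shift time so that the two final times coincide. The two Gaussian fields then differ by $P_s$ applied to a tame profile, which has $\|\cdot\|_L$ norm $O_\prec(K^{-1/2})$. This gives the bound on $z_j(s)-z_j(s')$.

It remains to show that $\cT_s\Phi-\Theta$ has size $K^{-3/2}M$.

\smallskip

$\bullet$ \emph{Values.} By \eqref{EqLin1} and \eqref{EqIota},
\begin{equation}\label{EqValues}
\Delta:=\Phi\big(h^\ph(s)\big)-\Phi\big(Y(s)+\rho*\iota\ph\big)\prec K^{-3/2}M .
\end{equation}

\smallskip

$\bullet$ \emph{Increments.} We compare $\ph$ and $\ph+\psi$. After cutting the segment between them into $N$ equal pieces, we may assume that $\|\psi\|_\infty\le1$. Let $\tilde h$ be the solution started from $\ph$ whose noise is shifted by $k_\psi$. We claim that
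\begin{equation}\label{EqResponse}
\big\|\tilde h(s)-h^\ph(s)-\rho*\iota\psi\big\|_\infty\prec K^{-2}L^{1/2}\|\psi\|_{L'} .
\end{equation}

Cut $[s-L^2,s]$ at times $t_i$ with spacing in $[1/2,1]$. Let $h_i$ be the solution for which the shift is switched off at time $t_i$. By the maximum principle, each $h_i$ is within $O_\prec(1)$ of $h^\ph$, so it stays tame. Set $g_i(t):=\int_{t_i}^t\rho*k_\psi$.

On $[t_i,t_{i+1}]$, the function $h_{i+1}-h_i-g_i$ solves an equation of the form \eqref{EqDiff} with null initial condition and source $\partial_x(\tilde a\,\partial_xg_i)+\theta b\,\partial_xg_i$. By (A3) in Appendix \ref{AppBasics} and by \eqref{EqIota}, it is $O_\prec(L^{-5/2}\|\psi\|_{L'})$, whereas $g_i\prec L^{-3/2}\|\psi\|_{L'}$.

After time $t_{i+1}$, the solutions $h_i$ and $h_{i+1}$ have the same noise. If $s-t_{i+1}\ge K^{-4}L^2$, we can apply \eqref{EqLin2}. Since $L^{-1}\le K^{-2}$, we get
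\[
h_{i+1}(s)-h_i(s)=\int_{t_i}^{t_{i+1}}P_{s-t}(\rho*k_\psi)\,dt+O_\prec\big(K^{-2}L^{-3/2}\|\psi\|_{L'}\big).
\]
For the $O(K^{-4}L^2)$ remaining indices, the maximum principle bounds both the left hand side and the integral by $O_\prec(L^{-3/2}\|\psi\|_{L'})$. Summing over $i$ proves \eqref{EqResponse}.

Combining \eqref{EqResponse} with \eqref{EqLin2} and \eqref{EqIota} gives
\[
\|h^{\ph+\psi}(s)-\tilde h(s)\|_L\prec K^{-3/2}\|\psi\|_{L'}.
\]
By the Cameron--Martin formula,
\[
\cT_s\Phi(\ph+\psi)=\E\big[\Phi(h^\ph(s))\,\cE(k_\psi)\big]+O_\prec\big(K^{-3/2}M\|\psi\|_{L'}\big).
\]
In the same way, $\Theta(\ph+\psi)=\E[\Phi(Y(s)+\rho*\iota\ph)\,\cE(k_\psi)]$, with no error. So the increment of $\cT_s\Phi-\Theta$ between $\ph$ and $\ph+\psi$ is
\[
\E\big[\Delta\,(\cE(k_\psi)-1)\big]+O_\prec\big(K^{-3/2}M\|\psi\|_{L'}\big).
\]
We conclude from \eqref{EqValues} and the bound $\|\cE(k_\psi)-1\|_{L^2(\Omega)}\prec\|\psi\|_{L'}$.
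\end{proof}

Call a locally Lipschitz function $f$ \emph{admissible} if it is even or odd and $|f(v)|+|f'(v)|\lesssim1+v^2$. Set $\alpha_f:=1$ if $f$ is even, and $\alpha_f:=1/2$ if $f$ is odd. The observables
\[
\Phi^f_t(\ph):=\E\,f\big(v^\ph(t,0)\big),\qquad t\ge1,
\]
have the parity of $f$, and $\Phi^f_{t+s}=\cT_s\Phi^f_t$. By Lemma \ref{LemBasic}(b,c) and the Gaussian bound (A1), there is $C_0\ge3$ such that, for tame $\ph,\psi$ and $r^2\le\ell\le r^3$,
\begin{equation}\label{EqCrude}
f\big(v^\ph(\ell^2,x)\big)\prec r^{C_0-3},\qquad\big(f(v^\ph)-f(v^\psi)\big)(\ell^2,x)\prec r^{C_0-3}\|\ph-\psi\|_{\ell,x}.
\end{equation}

\begin{cor}\label{CorSize}
In the setting of Proposition \ref{PropExt}, let $f$ be admissible and $r^2\le\ell\le L_+$. Then $\Phi^f_{\ell^2}-\Phi^f_{L_+^2}(0)$ has size $r^{C_0}\ell^{-\alpha_f}$ at scale $\ell$.

Let $f$ be odd and $\ell_1\ge r^2$. If $\Phi^f_{\ell^2}$ has size $M\ell^{-1/2}$ at scale $\ell$ for all $\ell\in[\ell_1,K_0\ell_1]$, then this holds for all $\ell\in[\ell_1,L_+]$.
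\end{cor}

\begin{proof}
By Theorem \ref{ThmStep}, passing from $\ell$ to $K_0\ell$ multiplies the size by $K_0^{-\alpha_f}$, up to an additive constant in the even case. Start from \eqref{EqCrude}, or from the assumed bound, and iterate a bounded number of times. To identify the constant, note that $\Phi^f_{L_+^2}(0)$ is the average of $\Phi^f_{\ell^2}$ over the tame profile $h^0(L_+^2-\ell^2)$.
\end{proof}

\subsection{A Boltzmann--Gibbs estimate}

Bounds on conditional expectations give bounds on time integrals. For an adapted random field $X$, set $X_\ell(t,x):=\E[X(t,x)\,|\,\cF_{t-\ell^2}]$.

\begin{prop}\label{PropBG}
Let $\ell_0\ge1$ be dyadic, let $4\ell_0^2\le T\le N^2$, and set $\omega(t,x):=(T/t)^{1/4}e^{|x|/\sqrt T}$. Let $B$ be deterministic. Assume that $X\prec\omega B/\ell_0$ for $4\ell_0^2\le t\le T$. Assume also that $X_\ell\prec\omega B/\ell$ for all dyadic $\ell\ge\ell_0$ and $4\ell^2\le t\le T$. Then
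\[
\int_{4\ell_0^2}^T\big(\partial_x^jP_{T-t}X(t)\big)(0)\,dt\prec B\,T^{(1-j)/2},\qquad j=0,1.
\]
\end{prop}

\begin{proof}
Let $\ell(t)$ be the largest dyadic number with $4\ell(t)^2\le t$, and write
\[
X=(X-X_{\ell_0})+\sum_{\ell_0\le\ell<\ell(t)}(X_\ell-X_{2\ell})+X_{\ell(t)} .
\]
The spatial integral of $|\partial_x^jP_{T-t}|\,\omega$ is at most a constant times $m(t):=(T/t)^{1/4}(T-t)^{-j/2}$. So the last term contributes
\[
O_\prec\Big(B\int_0^Tt^{-1/2}m(t)\,dt\Big)=O_\prec\big(BT^{(1-j)/2}\big).
\]
For the term $X_\ell-X_{2\ell}$, cut time into blocks $I$ of length $4\ell^2$. The integrals over the blocks of even rank are martingale differences, and so are those over the blocks of odd rank. By Burkholder's inequality, the sum is dominated by
\[
\frac B\ell\,\Big(\sum_I\Big(\int_Im\Big)^2\Big)^{1/2}\lesssim B\,T^{(1-j)/2}\log N.
\]
The first term is treated in the same way, and there are $O(\log N)$ terms.
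\end{proof}

\section{Convergence to the KPZ equation}\label{SecMain}

We proceed in three steps. We identify the coefficients at a scale where the asymmetry is not yet felt, we run the induction, and we apply the Cole--Hopf transform. Fix a dyadic $L_1\in[N^{1/10},2N^{1/10})$, and set
\[
c_1:=c_0/400,\qquad R:=N\,r^{-2C_0-2}.
\]
Denote by $\bar h^p$ the solution of \eqref{EqMicro} on the whole line, with $\theta=0$ and initial condition $px$, and by $\bar v^p$ its slope. Its law does not depend on $N$ or $G$.

\medskip

\noindent\textbf{Step 1.} The following statement plays the role of the equivalence of ensembles.

\begin{prop}\label{PropCoeff}
For every even admissible $f$, the limit
\begin{equation}\label{EqLambda}
\lambda(f):=\lim_{p\to0^+}p^{-2}\,\E\Big[f\big(\bar v^p(p^{-4},0)\big)-f\big(\bar v^0(p^{-4},0)\big)\Big]
\end{equation}
exists. It equals $\nu$ for $f(v)=vA(v)$. For $N^{1/10}\le\ell\le N^{1/9}$, the following bounds hold at scale $\ell$.
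\begin{itemize}
\item The observable $\Phi^J_{\ell^2}$ has size $N^{-c_1}\ell^{-1/2}$.
\item If $\lambda(f)=0$, then $\Phi^f_{\ell^2}-\Phi^f_{\ell^2}(0)$ has size $N^{-c_1}\ell^{-1}$.
\end{itemize}
\end{prop}

\begin{proof}
By Theorem \ref{ThmHom}, Proposition \ref{PropExt} and Corollary \ref{CorSize} apply at all scales up to $N^{1/4}$. Theorem \ref{ThmHom} also allows us to use Theorem \ref{ThmStep} with
\[
K=N^{c_0/100},\qquad L'=\ell,\qquad L=\ell/K.
\]
This ratio $K$ does not depend on $\delta$. We take $\delta$ so small that $r^{C_0}K^{-1/2}\le N^{-c_1}$. We obtain numbers $\nu'$ and $\lambda'(f)$ such that, for all $t\in[\ell^2/4,\ell^2]$,
\begin{align}
\Phi^J_t(\ph)&=\nu'\,\partial_xP_{t-L^2}\ph(0)+\big(\text{size }N^{-c_1}\ell^{-1/2}\big),\label{EqOdd}\\
\Phi^f_t(\ph)-\Phi^f_t(0)&=\lambda'(f)\,\big(\partial_xP_{t-L^2}\ph(0)\big)^2+\big(\text{size }N^{-c_1}\ell^{-1}\big).\label{EqEven}
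\end{align}
These numbers can be taken independent of $t$ by the last assertion of Theorem \ref{ThmStep}.

\smallskip

$\bullet$ \emph{The number $\nu'$ is small.} Take $\ph=\ell^{1/2}\sin(\zeta x)$, with $\zeta\in\frac{2\pi}N\mathbb Z\cap[\frac1\ell,\frac2\ell]$, and set
\[
y(t):=e^{\nu\zeta^2t}\,\frac2N\int_0^N\E h^\ph(t,x)\sin(\zeta x)\,dx .
\]
On $[\ell^2/4,\ell^2]$, Theorem \ref{ThmHom} gives $y(t)=\ell^{1/2}+O_\prec(\ell^{1/2-c_0})$. On the other hand, \eqref{EqMicro} and \eqref{EqOdd} give
\[
y'(t)=-\nu'\zeta^2\ell^{1/2}e^{\nu\zeta^2L^2}+O_\prec\big(N^{-c_1}\ell^{-3/2}+\theta r^{C_0}\big).
\]
Integrating in time yields $\nu'\prec N^{-c_1}$. This proves the bound on $\Phi^J$.

\smallskip

$\bullet$ \emph{The numbers $\lambda'(f)$ converge.} For $0\le p\le2\ell^{-1/2}$, let $\ph_p$ be the function $px$, cut off smoothly at distance $\ell\log^2N$. It is tame. Couple the periodic noise and the noise on the line so that they agree on $[-N/4,N/4]$. By Lemma \ref{LemBasic}(c,d), for $t\in[\ell^2/4,\ell^2]$ one has
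\[
(h^{\ph_p}-\bar h^p)(t,0)\prec\theta\ell^2,\qquad(v^{\ph_p}-\bar v^p)(t,0)\prec r^C\theta\ell^2 .
\]
Since $\theta\ell^3\le N^{-1/6}$, we deduce from \eqref{EqOdd} and \eqref{EqEven} that
\begin{equation}\label{EqLine}
\begin{gathered}
\E J\big(\bar v^p(t,0)\big)\prec N^{-c_1}\ell^{-1/2},\\
\E\big[f(\bar v^p(t,0))-f(\bar v^0(t,0))\big]=\lambda'(f)\,p^2+O_\prec\big(N^{-c_1}\ell^{-1}\big).
\end{gathered}
\end{equation}
Let $g(\ell)$ be the expression under the limit in \eqref{EqLambda}, for $p=\ell^{-1/2}$. By \eqref{EqLine}, one has $g(\ell')=\lambda'(f)+O_\prec(N^{-c_1})$ for $\ell'\in[\ell/2,\ell]$. The function $g$ does not depend on $N$, so we can take $N=\ell^{10}$. We find that $g$ oscillates by at most $\ell^{-10c_1+o(1)}$ on $[\ell/2,\ell]$.

Hence $g$ converges at this rate, and $\lambda'(f)=\lambda(f)+O_\prec(N^{-c_1})$. With \eqref{EqEven}, this proves the bound on $\Phi^f$.

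\smallskip

$\bullet$ \emph{The case $f(v)=vA(v)$.} The field $\bar h^p-px$ is stationary in space. With $q:=\int\rho^2$, It\^o's formula at $x=0$ gives
\[
\frac d{dt}\,\E\big[(\bar h^p)^2\big]=-2\,\E\big[(\bar v^p-p)A(\bar v^p)\big]+q .
\]
Take $p=\ell^{-1/2}$, subtract the same identity for $p=0$, and integrate over $[\ell^2/4,\ell^2]$. At $x=0$ one has $\bar h^0\prec\ell^{1/2}$. By Theorem \ref{ThmHom} and the coupling above, one also has $\bar h^p-\bar h^0\prec\ell^{1/2-c_0}$. So the left hand side is $o(\ell)$.

Since $\E\bar v^p=p$, the first line of \eqref{EqLine} gives $\E A(\bar v^p)=\nu p+o(p)$. The right hand side is therefore $-\frac32\big(\lambda(f)-\nu\big)\ell+o(\ell)$. It follows that $\lambda(f)=\nu$.
\end{proof}

\noindent\textbf{Step 2.} We can now recover the loss in Proposition \ref{PropExt} and close the induction.

\begin{prop}\label{PropInd}
The dynamics is $\eta_0$-linear at all scales in $[r,R]$. Moreover, there is a constant $\mathsf c\prec r^{C_0}$ such that $\hat h^\ph(t):=h^\ph(t)-\theta\mathsf c\,t$ satisfies, for tame $\ph$,
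\begin{equation}\label{EqHeight}
\hat h^\ph(t,x)-\ph(x)\prec r^{C_0}+t^{1/4},\qquad t\le R^2.
\end{equation}
\end{prop}

\begin{proof}
Assume $\eta_0$-linearity on $[r,L]$, with $N^{1/4}\le L\le R$. This holds for $L=N^{1/4}$ by Theorem \ref{ThmHom}. Set $\mathsf c:=\Phi^G_{L_+^2}(0)$. Corollary \ref{CorSize} and Proposition \ref{PropCoeff} give the following sizes at each scale $\ell\in[r^2,L_+]$:
\[
\Phi^G_{\ell^2}-\mathsf c:\ \ r^{C_0}\ell^{-1},\qquad\qquad\Phi^J_{\ell^2}:\ \begin{cases}r^{C_0}\ell^{-1/2}&\text{if }\ell\le L_1,\\ N^{-c_1}\ell^{-1/2}&\text{if }\ell\ge L_1.\end{cases}
\]
Let $N^{1/2}\le T\le(L_+\wedge R)^2$. Duhamel's formula reads
\begin{equation}\label{EqDuhamel}
\hat h^\ph(T)-P_T\ph-Y(T)=\int_0^T\partial_xP_{T-t}J(v^\ph)\,dt+\theta\int_0^TP_{T-t}\big(G(v^\ph)-\mathsf c\big)dt .
\end{equation}
For $X=f(v^\ph)$, the Markov property gives
\[
X_\ell(t,x)=\Phi^f_{\ell^2}\big(h^\ph(t-\ell^2,x+\cdot)\big),
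\]
and this profile is tame by Proposition \ref{PropExt}(i). The field $X$ itself is bounded by \eqref{EqCrude}, restarted at time $t-r^4$.

So Proposition \ref{PropBG} applies with $\ell_0=r^2$. We take $B=r^{C_0}L_1^{1/2}+N^{-c_1}T^{1/4}$ for the first integral, and $B=r^{C_0}$ for the second. The times $t\le4r^4$ are handled with the $L^2$ bound of Lemma \ref{LemBasic}(b). The right hand side of \eqref{EqDuhamel} is thus dominated by
\begin{equation}\label{EqClose}
r^{C}L_1^{1/2}+N^{-c_1}T^{1/4}+\theta r^{C_0}T^{1/2}\lesssim\eta_0T^{1/4}.
\end{equation}
Here we used that $\theta r^{C_0}R^{1/2}=r^{-1}$ and that $\delta$ is small. This gives \eqref{EqLin1} at scale $\sqrt T$.

For \eqref{EqLin2}, take $x=0$ and subtract the identities \eqref{EqDuhamel} for $\ph$ and $\psi$. For $4\ell^2\le t\le T$, Proposition \ref{PropExt}(iii) and \eqref{EqNorms} give
\[
\|w(t-\ell^2)\|_{\ell,x}\prec\omega(t,x)\,\|w(0)\|_{\sqrt T}.
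\]
So Proposition \ref{PropBG} applies to $X=f(v^\ph)-f(v^\psi)$, with the same values of $B$ multiplied by $\|w(0)\|_{\sqrt T}$. For $t\le4r^4$, use $|X|\lesssim|\partial_xw|$ together with (A1) and (A2). These times contribute
\[
O\big(r^2T^{1/4}(T^{-1/2}+\theta)\,\|w(0)\|_{\sqrt T}\big).
\]
Then \eqref{EqClose} gives \eqref{EqLin2}.

We have extended $\eta_0$-linearity from $L$ to $K_0L\wedge R$. A bounded number of steps reaches $R$. One last application, with $L=R$, defines $\mathsf c$ and gives \eqref{EqHeight} for $t\ge N^{1/2}$. For smaller times, \eqref{EqHeight} follows from Lemma \ref{LemBasic}(b).
\end{proof}

\noindent\textbf{Step 3.} Set
\[
\lambda:=\lambda(G),\qquad\kappa:=\lambda/\nu,\qquad\gamma:=\theta\kappa,\qquad F(v):=G(v)-\kappa\,vA(v).
\]
By Proposition \ref{PropCoeff}, $\lambda(F)=0$. Let
\[
Z:=e^{\gamma\hat h^\ph},\qquad U:=(Z-1)/\gamma,
\]
with $U:=\hat h^\ph$ if $\gamma=0$. One has $\partial_xU=Zv$ and $Z\partial_xA(v)=\partial_x(ZA(v))-\gamma ZvA(v)$. For any constant $\mathsf c'$, It\^o's formula thus gives
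\begin{equation}\label{EqIto}
dU=\Big(\nu\partial_x^2U+\partial_x\big(ZJ(v)\big)+\theta Z\big(F(v)-\mathsf c'\big)+\mu Z\Big)dt+Z\,(\rho*dW),
\end{equation}
where $\mu:=\theta(\mathsf c'-\mathsf c)+\gamma q/2$. The two terms containing $v$ are small by a power of $N$ that does not depend on $\delta$.

\begin{prop}\label{PropErr}
There is a constant $\mathsf c'\prec r^{C_0}$ with the following property. Let $\ph$ be tame, with $\sup e^{|\gamma\ph|}\prec1$. Let $g$ be a bounded deterministic function of time, and let $N^{1/2}\le T\le R^2$. Then
\[
\int_0^Tg(t)\,P_{T-t}\Big(\partial_x\big(ZJ(v)\big)+\theta Z\big(F(v)-\mathsf c'\big)\Big)dt\prec N^{1/2-c_1}.
\]
\end{prop}

\begin{proof}
$\bullet$ \emph{Weighted observables.} For $t\le R^2$, set
\[
e_t(\ph):=\exp\big(1\wedge\gamma(\hat h^\ph(t,0)-\ph(0))\big),\qquad\Psi^f_t(\ph):=\E\big[e_t(\ph)\,f(v^\ph(t,0))\big].
\]
By \eqref{EqHeight} and \eqref{EqLin2}, for $t=\ell^2\ge r^{4C_0}$,
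\begin{equation}\label{EqWeight}
e_t(\ph)-1\prec\theta\ell^{1/2},\qquad e_t(\ph)-e_t(\psi)\prec\theta\ell^{1/2}\|\ph-\psi\|_\ell,\qquad\theta\ell^{1/2}\le r^{-1}.
\end{equation}
In particular, the truncation acts only on a negligible event. So for tame $\ph$, up to a negligible error,
\begin{equation}\label{EqSemi}
\Psi^f_{t+s}(\ph)=\E\big[e_s(\ph)\,\Psi^f_t(h^\ph(s))\big].
\end{equation}
We claim that, for each $\ell\in[L_1,R]$, there is a constant $\mathsf c(\ell)$ such that, at scale $\ell$,
\begin{equation}\label{EqWeighted}
\Psi^J_{\ell^2}\ \text{ has size }N^{-c_1}\ell^{-1/2},\qquad\Psi^{F-\mathsf c(\ell)}_{\ell^2}\ \text{ has size }N^{-c_1}\ell^{-1}.
\end{equation}

For $\ell\le K_0L_1$, this follows from Proposition \ref{PropCoeff}. Indeed $\Psi^f_{\ell^2}-\Phi^f_{\ell^2}$ has size $\theta\ell^{1/2}r^{C_0}$, by \eqref{EqCrude}, \eqref{EqWeight} and Proposition \ref{PropExt}(iii).

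To pass from $\ell$ to $K_0\ell$, use \eqref{EqSemi}. If $\Psi^f_{\ell^2}$ has size $M$, then replacing $e_s$ by $1$ creates an error of size $r^{-1}M\le K_0^{-3/2}M$. So Theorem \ref{ThmStep} applies as before. In the even case it produces a constant $z_0\prec M$, and we set $\mathsf c(K_0\ell):=\mathsf c(\ell)+z_0$. This removes the constant up to $z_0(1-\Psi^1_{K_0^2\ell^2})$, which also has size $r^{-1}M$. The claim follows.

By \eqref{EqSemi}, one has $\Psi^{F-\mathsf c(\ell)}_{R^2}(0)\prec N^{-c_1}\ell^{-1}$. Comparing with the case $\ell=R$ gives $\mathsf c(\ell)-\mathsf c(R)\prec N^{-c_1}\ell^{-1}$. Hence \eqref{EqWeighted} holds for all $\ell$ with the single constant $\mathsf c':=\mathsf c(R)$.

\smallskip

$\bullet$ \emph{Time integrals.} We truncate the ratio $Z(t,x)/Z(0,x)$ as above. The times $t\le4L_1^2$ contribute $O_\prec(r^CL_1^2)$, by Lemma \ref{LemBasic}(b).

For $X=gZJ(v)$, apply Proposition \ref{PropBG} with $\ell_0=L_1$ and $B=r^{C_0}L_1+N^{-c_1}R^{1/2}$. This gives the required bound.

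For $X=gZ(F(v)-\mathsf c')$, apply Proposition \ref{PropBG} to the field $X_{L_1}$, with $\ell_0=L_1$ and $B=N^{-c_1}$. Its contribution is dominated by $\theta N^{-c_1}R\le N^{1/2-c_1}$.

For the remaining field $X-X_{L_1}$, we also average in space. Consider a time block $[s+L_1^2,s+2L_1^2]$, and condition on $\cF_s$. The field is then centred, and it is $O_\prec(r^{C_0})$. By Lemma \ref{LemBasic}(c,d), its value at $x$ depends only on the noise within distance $O(L_1\log^2N)$ of $x$, up to a negligible error.

Cutting space into intervals of that length writes the integral over the block as a bounded number of sums of independent centred variables. For the $i$-th block before time $T$, the heat kernel has width $\sqrt i\,L_1$, so this integral is $O_\prec(r^{C_0}L_1^2\,i^{-1/4})$. The blocks form two sequences of martingale differences. Their sum is therefore $O_\prec(r^{C_0}L_1^{3/2}R^{1/2})$. After multiplication by $\theta$, this is much smaller than $N^{1/2-c_1}$.
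\end{proof}

\begin{thm}\label{ThmMain}
Let $\nu$ be the constant from Theorem \ref{ThmHom}, and let $\lambda=\lambda(G)$ be given by \eqref{EqLambda}. There are constants $C_\eps$ and $c>0$, depending only on $a$, $G$ and $\rho$, with the following property. Let $u_0$ be a continuous function on $\R/\mathbb Z$. Let $u_\eps$ and $u$ be the solutions of \eqref{EqMacro} and \eqref{EqKPZ} started from $u_0$ and driven by the same white noise. Then, for every $T<\infty$,
\[
\sup_{[0,T]\times\R/\mathbb Z}|u_\eps-u|\longrightarrow0\qquad\text{in probability, as }\eps\to0 .
\]
If $u_0$ is $1/2$-H\"older, this supremum is at most $\eps^c$ with probability tending to one.
\end{thm}

\begin{proof}
Set $C_\eps:=\eps^{-3/2}(\theta\mathsf c+\mu)$. Then $\tilde h^\ph:=\hat h^\ph-\mu t$ is the microscopic form of the solution of \eqref{EqMacro}.

We first bound $\mu$. Write the mild form of \eqref{EqIto} for $\ph=0$ at time $R^2$. The function $U$ and the stochastic integral are $O_\prec(R^{1/2})$, and $Z$ is close to $1$. Proposition \ref{PropErr} then gives $\mu R^2\prec R^{1/2}+N^{1/2-c_1}$. Hence $\gamma\mu R^2\to0$.

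\smallskip

$\bullet$ \emph{One time interval.} Let $\ph$ be as in Proposition \ref{PropErr}. Define $\tilde Z$ and $\tilde U$ from $\tilde h^\ph$ in the same way as $Z$ and $U$. They satisfy \eqref{EqIto} without the term $\mu Z$.

Let $H^\ph$ be the microscopic form of the solution of \eqref{EqKPZ}, started from $\ph$. Define $Z^H$ and $U^H$ from it, so that
\[
dU^H=\nu\partial_x^2U^H\,dt+Z^H\,dW .
\]
Since $\gamma^2R\le1$, the usual estimates on the mild form of this linear equation give $Z^H\prec1$ up to time $R^2$. They also give $U^H(t)-U^H(0)\prec r^{1/2}+t^{1/4}$, and they show that $U^H$ oscillates by $O_\prec(r^{1/2})$ on unit spacetime cells.

Set $D:=\tilde U-U^H$. For $t\le N^{1/2}$, the preceding bounds and \eqref{EqHeight} give $D\prec N^{1/8}$. For $N^{1/2}\le t\le R^2$, write $P=P_{t-s}(x-\cdot)$. Proposition \ref{PropErr}, with $g(s)=e^{-\gamma\mu s}$, gives
\[
D(t,x)=O_\prec(N^{1/2-c_1})+\int_0^t\big\langle\rho*(PZ^H)-PZ^H,dW_s\big\rangle+\gamma\int_0^t\big\langle\rho*(PD),dW_s\big\rangle .
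\]
One has
\[
\iint P^2\lesssim R,\qquad\iint|P(\cdot+y)-P|^2\lesssim1\quad\text{for }|y|\le1.
\]
So the first stochastic integral is $O_\prec(1+|\gamma|r^{1/2}R^{1/2})$.

Let $\tau$ be the first time at which $\sup_x|\gamma(\tilde h^\ph-\ph)|=1$. The event $\{\tau\le R^2\}$ is negligible. By Burkholder's inequality, the quantity $d_p:=\sup_{t\le R^2,x}\|\mathbf 1_{t\le\tau}D(t,x)\|_{L^p(\Omega)}$ satisfies
\[
d_p\le O_\prec(N^{1/2-c_1})+C_p\,|\gamma|R^{1/2}d_p .
\]
Since $\gamma R^{1/2}\to0$, we get $D\prec N^{1/2-c_1}$. Lemma \ref{LemBasic}(b) extends this bound from a unit grid to all points. As $\tilde Z^{-1}\prec1$ and $\gamma D\prec N^{-c_1}$, we can take logarithms, and we obtain
\begin{equation}\label{EqWindow}
\sup_{t\le R^2}\big\|\tilde h^\ph(t)-H^\ph(t)\big\|_\infty\prec N^{1/2-c_1}.
\end{equation}

\smallskip

$\bullet$ \emph{Adding up the errors.} Let $u_0$ be $1/2$-H\"older, and let $\tilde h$ and $H$ be the microscopic forms of $u_\eps$ and $u$. The solution of the multiplicative heat equation is almost surely positive \cite{Mu}. It is $\beta$-H\"older in space for every $\beta<1/2$, uniformly on $[0,T]$ \cite{Wa}. The same regularity therefore holds for $u$. So there is $B_N=N^{o(1)}$ such that, with probability tending to one,
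\[
\|H(t)\|_*+\sup e^{|\gamma H(t)|}\le B_N\qquad\text{for all }t\le TN^2.
\]

Apply \eqref{EqWindow} at each time $t_k=kR^2$, with $\ph=H(t_k)$. By the maximum principle, $\tilde h$ stays within $\|\tilde h(t_k)-H(t_k)\|_\infty$ of the solution of the model restarted from $H(t_k)$. The errors therefore add up. Going back to macroscopic units, for any $\alpha>0$ and with probability tending to one,
\[
\sup_{[0,T]\times\R/\mathbb Z}|u_\eps-u|\le\Big(1+\frac{TN^2}{R^2}\Big)N^{\alpha-c_1}\lesssim r^{4C_0+4}N^{\alpha-c_1}.
\]
The exponents $c_1$ and $C_0$ do not depend on $\delta$. So this is at most $\eps^{c_1/2}$ when $\delta$ and $\alpha$ are small.

Both equations are contractions for the uniform norm. The case of a continuous $u_0$ follows by approximation.
\end{proof}

\noindent\textbf{Remarks. 1.} \emph{The coefficient $\lambda$ is a linear function of $G$, and this function is not zero. Indeed, the convergence in \eqref{EqLambda} is uniform over functions $f$ that satisfy the admissibility bound with a given constant. For the Lipschitz functions $G_n(v)=n\wedge vA(v)$, it follows that $\lambda(G_n)\to\nu>0$. So, for every diffusivity $a$, the limit equation is nonlinear for all $G$ outside a hyperplane.}

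\smallskip

\noindent\textbf{2.} \emph{By \eqref{EqLine}, one has $\nu=\lim_{p\to0^+}p^{-1}\,\E A\big(\bar v^p(p^{-4},0)\big)$. Thus $\nu$ is the linear response of the flux to a tilt, and $\lambda$ is the quadratic response of the growth velocity. No derivative of $G$ appears in \eqref{EqLambda}. The theorem covers the normal growth $G(v)=\sqrt{1+v^2}$ of \cite{KPZ}, as well as $G(v)=|v|$.}

\smallskip

\noindent\textbf{3.} \emph{The reflection symmetry removes the coefficient $z_1$ for even observables. Without it, one would have to work in a moving frame, and we do not treat this case. The Gaussian nature of the noise is used in an essential way in Theorem \ref{ThmStep}.}

\appendix

\section{Basics on parabolic equations}\label{AppBasics}

Consider the equation
\[
\partial_tw=\partial_x(\tilde a\,\partial_xw+g_1)+\theta b\,\partial_xw+g_0
\]
on a time interval $[0,L^2]$ with $\theta L\le1$. The coefficient $\tilde a$ is measurable with values in $[\Lambda^{-1},\Lambda]$, and $b$ is bounded. Write $Q_I:=[0,L^2]\times I$. We use the following classical facts \cite{Ar,LSU}.

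\begin{itemize}
\item[(A1)] The fundamental solution $\Gamma(t,x;s,y)$ is a probability density in $y$. It is at most $C(t-s)^{-1/2}e^{-c|x-y|^2/(t-s)}$, and it is H\"older continuous in all its variables at scale $\sqrt{t-s}$.

\item[(A2)] For $|I|\ge L$, one has
\[
\fint_{Q_I}(\partial_xw)^2\lesssim L^{-2}\sup_{Q_{2I}}w^2+\fint_{Q_{2I}}\big(g_1^2+L^2g_0^2\big).
\]

\item[(A3)] If $w(0)=0$, then
\[
|w|\lesssim L\|g_1\|_\infty+L^2\sup_{|I|=L}\Big(\fint_{Q_I}g_0^2\Big)^{1/2}.
\]
On a bounded interval, one adds the supremum of the lateral boundary values, multiplied by $e^{-cd/L}$ at distance $d$ from the boundary.

\item[(A4)] There is $p>2$ such that, if $b=g_0=g_1=0$,
\[
\|\partial_xw\|_{L^p([0,L^2]\times\R)}\lesssim L^{2/p}\|\partial_xw(0)\|_{L^p(\R)} .
\]
\end{itemize}
The last one is Meyers' estimate. The operator $\partial_x(\partial_t-\Lambda\partial_x^2)^{-1}\partial_x$ has norm close to $\Lambda^{-1}$ on $L^p$ for $p$ close to $2$. So the estimate follows from a Neumann series for $\partial_x(w-w(0))$.

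\smallskip

In the rest of this appendix, any positive constant can play the role of $\nu$. For a solution $h$ of \eqref{EqMicro}, the function $h-Y$ solves, path by path, a uniformly monotone equation with a Lipschitz lower order term. This gives existence, uniqueness and the Markov property for continuous initial conditions. The same holds on the line, in the class of functions of polynomial growth.

The equation for $h-Y$ has the above linear form, with $g_1=J(\partial_xY)$ and $g_0=\theta G(\partial_xY)$. The spatial derivatives of $Y$ have bounded variances. By (A3) and the maximum principle, in each unit of time $\osc h^\ph$ increases by at most a random variable whose moments are bounded by powers of $N$. Together with point (c) below, this bounds the moments of $\osc h^\ph(t)$ and $v^\ph(t,x)$ by powers of $N+\osc\ph$, for $1\le t\le N^2$.

We call \emph{flat solution} the solution with $\theta=0$ and null initial condition, on the circle or on the line.

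\begin{lem}\label{LemBasic}
Let $1\le L\le2N^{1/4}$ and $|I|=L$.
\begin{itemize}
\item[(a)] The flat solution has mean zero. It satisfies $\sup_{Q_I}|h|\prec L^{1/2}$ and $\fint_{Q_I}v^2\prec1$.

\item[(b)] If $\ph$ is tame and $L\ge r$, then $\sup_{Q_I}|h^\ph-\ph|\prec L^{1/2}$ and $\fint_{Q_I}(v^\ph)^2\prec1$.

\item[(c)] Let $h,h'$ solve \eqref{EqMicro} on $[t-1,t]\times[x-1,x+1]$, with the same noise and with asymmetries $\theta_1,\theta_2\in\{0,\theta\}$. Let $B\ge1$ bound their oscillations there, as well as a H\"older norm there of $Y_{t-1}$ and of its first two spatial derivatives. Then
\[
|v(t,x)|\lesssim B,\qquad|v-v'|(t,x)\lesssim B^C\big(\osc(h-h')+|\theta_1-\theta_2|\big).
\]

\item[(d)] Let $h,h'$ be two solutions that have the same initial condition and the same noise on $|x|\le L\log^2N$. Assume that they are bounded there by a power of $N$. Then, for $t\le L^2$, their difference is negligible on half of this interval. If instead $h=h^\ph$ is as in (b) and $h'$ has no asymmetry, this difference is $O_\prec(\theta L^2)$.
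\end{itemize}
\end{lem}

\begin{proof}
(a) The mean vanishes because the equation is in divergence form and the solution is stationary in space. Shifting the noise by $k$ changes $h(t,x)$ by $\iint\Gamma\,(\rho*k)$. By (A1), this is at most $CL^{1/2}\|k\|_{L^2}$. Gaussian concentration gives the bound at each point. A union bound and the H\"older continuity of $h$ give the bound on the supremum. Then apply (A2) to $h-Y$.

(b) The difference between $h^\ph$ and the flat solution solves the linear equation with initial condition $\ph$. Its source $g_0$ is $\theta G$ evaluated at the slope of the flat solution. Use (A1), (A3), point (a) and $\theta L^2\lesssim1$. Then apply (A2) to $h^\ph-Y$, minus a constant.

(c) By (A2), the local $L^2$ norm of $v$ is $O(B)$. The function $y=v-\partial_xY_{t-1}$ solves
\[
\partial_ty=\partial_x\big(a(v)\,\partial_xy+(a(v)-\nu)\,\partial_x^2Y_{t-1}+\theta_1G(v)\big).
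\]
The De Giorgi--Nash estimate bounds an interior H\"older norm of $v$ by $O(B)$. The same holds for $v'$, and hence for $\tilde a$. Schauder's estimate for $h-h'$, on a cylinder of size $B^{-C}$, gives the second bound. Schauder's theory also shows that $h$ is twice differentiable in space at positive times, which justifies our uses of It\^o's formula.

(d) Apply (A3) to $h-h'$. The source $g_0$ is zero in the first case, and equals $\theta G(v^\ph)$ in the second.
\end{proof}

\section{Homogenisation at small scales}\label{AppHom}

We prove Theorem \ref{ThmHom}. The coefficient $\tilde a$ is close to a coefficient that is independent over successive time slabs. For such a coefficient, a martingale argument applies, as for random walks in spacetime independent environments \cite{RS}. A general quantitative theory of parabolic homogenisation is developed in \cite{ABM}; the direct argument below is enough here.

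\begin{prop}\label{PropKernel}
There are $\nu>0$ and $c>0$, depending only on $a$ and $\rho$, such that the following holds. Let $r\le L\le N^{1/4}$, and let $\Gamma$ be the fundamental solution of \eqref{EqDiff} for tame $\ph,\psi$. Then, for $0\le s<t\le L^2$ with $t-s\ge L^{2-c}$,
\[
\int\big|\Gamma(t,x;s,y)-P_{t-s}(x-y)\big|\,dy\prec L^{-c}.
\]
The same holds if $\theta$ is replaced by $0$ in \eqref{EqMicro}.
\end{prop}

\begin{proof}
Take $x=0$, and set $I:=[-L\log^2N,L\log^2N]$. Couple the periodic noise with a noise on the line, so that they agree on $[-N/4,N/4]$. For dyadic $m$, let $h^{(m)}$ be the solution on the line with $\theta=0$ that is reset to zero at each multiple of $m^2$. Set $a^{(m)}:=a(\partial_xh^{(m)})$.

\smallskip

$\bullet$ \emph{The coefficients are close.} On each time slab of length $m^2$, the function $h^{(2m)}-h^{(m)}$ solves a homogeneous linear equation. It is $O_\prec(m^{1/2})$ by Lemma \ref{LemBasic}(a). By (A2), the mean square of its slope is $O_\prec(m^{-1})$.

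In the same way, the slopes $v^\ph$ and $v^\psi$ differ from the slope of the flat solution by $O_\prec(L^{-1}+\theta^2L^2)$ in mean square on $Q_I$. Summing over dyadic scales, and using that $a$ is Lipschitz, we get
\begin{equation}\label{EqCoeffClose}
\fint_{Q_I}|\tilde a-a^{(m)}|^2\prec m^{-1},\qquad m\le L.
\end{equation}
From now on $m\in[\sqrt L/2,2\sqrt L]$.

\smallskip

$\bullet$ \emph{The solutions are close.} Let $f$ and $g$ be smooth bumps of height $1$ and width $\sigma\in[m,L]$, supported in $I/2$. Let $y$ solve \eqref{EqDiff}, and let $y'$ solve $\partial_ty'=\partial_x(a^{(m)}\partial_xy')$, both started from $f$ at time $s$. The energy estimate gives
\[
\|y(t)-y'(t)\|_{L^2}\lesssim\big\|(\tilde a-a^{(m)})\,\partial_xy'\big\|_{L^2}+\theta L\,\|\partial_xy'\|_{L^2}.
\]
The region outside $Q_I$ contributes a negligible amount, by (A1) and (A2). On $Q_I$, use H\"older's inequality, (A4) and \eqref{EqCoeffClose}. For some $c'>0$, we obtain
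\begin{equation}\label{EqStab}
\langle y(t)-y'(t),g\rangle\prec L^{1-c'}\,(L/\sigma).
\end{equation}

\smallskip

$\bullet$ \emph{Independent slabs.} Assume that $s$ and $t$ are multiples of $m^2$, with $t-s=nm^2$. Then $y'(t)=S_n\cdots S_1f$, where the solution operators $S_k$ of the slabs are independent and identically distributed. They preserve constants and integrals.

Their mean $\bar S$ is the convolution with an even probability density that satisfies a Gaussian bound at scale $m$. Write its variance as $2\nu_mm^2$. The number $\nu_m$ does not depend on $N$, and it stays in a compact subset of $(0,\infty)$. We have
\[
\langle y'(t)-\bar S^nf,g\rangle=\sum_{k=1}^n\big\langle S_{k-1}\cdots S_1f,\,(S_k-\bar S)^*\,\bar S^{n-k}g\big\rangle,
\]
which is a sum of martingale differences. In each bracket, the first function is bounded by $1$. The second one is centred and independent of the first. It is $O(m/\sigma)$ by (A1), and its integral outside $I$ is negligible in absolute value.

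This second function also has a short range of dependence. Resample the noise at distance more than $m\log^2N$ from a given point. By Lemma \ref{LemBasic}(d) and (A2), this changes $a^{(m)}$ negligibly in $L^2$ within a fixed fraction of that distance. By (A1) and the argument that led to \eqref{EqStab}, it changes the kernel of $S_k$ near the point negligibly. So, up to a negligible error, the range of dependence is $O(m\log^2N)$.

Each bracket is therefore $O_\prec\big((m/\sigma)(Lm)^{1/2}\big)$. By Burkholder's inequality, the sum is $O_\prec\big((L/\sigma)L^{3/4}\big)$. Moreover, Taylor's formula gives
\[
\big\|\bar S^nf-e^{\nu_m(t-s)\partial_x^2}f\big\|_\infty\lesssim nm^3\sigma^{-3}.
\]

\smallskip

$\bullet$ \emph{Conclusion.} Tested against $f$ and $g$, the kernel $\Gamma$ differs from the heat kernel of diffusivity $\nu_m$ by $O_\prec\big(L^{1-c'}(L/\sigma)^3\big)$, after decreasing $c'$. Take $\sigma=L^{1-c'/10}$, and take $c$ much smaller than $c'$. The H\"older continuity in (A1) turns this weak bound into a pointwise bound $O_\prec(L^{-1-c})$, and it removes the restriction on $s$ and $t$. With the Gaussian tails, we get the statement with $\nu_m$ in place of $\nu$.

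Apply this result with $\theta=0$, $L=m^2$ and $N=L^4$, for both $m$ and $2m$. It gives $|\nu_m-\nu_{2m}|\lesssim m^{-c}$. So $\nu_m$ converges at an algebraic rate to some $\nu>0$, and we conclude by decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHom}]
Take $L=\ell$ and $t=\ell^2$. Estimate \eqref{EqLin2} follows from Proposition \ref{PropKernel}, the Gaussian bound (A1) and the Cauchy--Schwarz inequality.

Let $h$ be the flat solution on the circle. The random variable $(h-Y)(t,x)$ is centred. Its Malliavin derivative at time $s$ is the periodisation of $\rho*\big(\Gamma(t,x;s,\cdot)-P_{t-s}(x-\cdot)\big)$, where $\Gamma$ corresponds to $\ph=\psi=0$ and $\theta=0$. Use Proposition \ref{PropKernel} for $t-s\ge\ell^{2-c}$, and (A1) for the other values of $s$. The $L^2$ norm of the derivative is then $O_\prec(\ell^{1/2-c_0})$, for some $c_0\in(0,1/2)$. The Gaussian Poincar\'e inequality in $L^p(\Omega)$ gives $h-Y\prec\ell^{1/2-c_0}$.

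Finally, $h^0-h\prec\theta\ell^2\le1$ by (A3), and $h^\ph-h^0-P_t\ph\prec\ell^{1/2-c_0}$ by \eqref{EqLin2}. Adding the three bounds gives \eqref{EqLin1}.
\end{proof}

\end{document}
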